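\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\T{{\mathcal T}}
\def\one{{\mathbf 1}}
\def\Pic{{\rm Pic}}
\def\rat{\dashrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]

\begin{document}

\title{On commuting dominant rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Ritt theorem to rational maps in any dimension. Two commuting dominant rational maps without a rank one factor are self-coverings of one orbifold. If one of them has large topological degree, then both are finite quotients of affine maps of a torus bundle over an abelian variety.
\end{abstract}

\section{Introduction}

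Let $X$ be an irreducible complex projective variety of dimension $k\geq 1$, and let $f$ and $g$ be dominant rational self-maps of $X$ which {\it commute}:
$$f\circ g=g\circ f.$$
In other words, $g$ is a semiconjugacy from $f$ to itself. For rational functions of degree at least two on $\C\P^1$, this equation was studied by Fatou \cite{fa} and Julia \cite{ju}, and solved by Ritt \cite{ri}. In the form given by Eremenko \cite{er}, the Ritt theorem says that either $f$ and $g$ have a common iterate, or they are self-coverings of one orbifold. In the second case they are powers, Chebyshev polynomials, or Latt\`es maps. This theorem underlies Pakovich's description of mutually semiconjugate rational functions \cite{pa}.

In higher dimension, Dinh and Sibony \cite{ds} treated holomorphic endomorphisms of $\C\P^k$ with multiplicatively independent degrees. Ji, Song, and Xie \cite{jsx} extended their theorem to polarized endomorphisms of normal projective varieties, and Kaufmann \cite{ka} settled the case of dependent degrees on $\C\P^2$. For maps with points of indeterminacy, see the work of Nie and Zhao \cite{nz} on skew products. In this paper we consider arbitrary dominant rational maps. We assume neither regularity nor a polarization, and we impose no condition relating the two degrees.

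Two kinds of commuting pairs have to be taken into account. We say that $f$ and $g$ have a {\it rank one factor} if there is a non-constant rational function $\varphi$ on $X$ such that
\begin{equation}\label{one}
\varphi\circ f^{a}\circ g^{b}=\varphi\circ f^{c}\circ g^{d}\qquad\text{for some } (a,b)\neq(c,d).
\end{equation}
The functions satisfying \eqref{one} define a quotient $X\rat B$ of positive dimension on which the induced maps satisfy the same relation. For rational functions of degree at least two on $\C\P^1$, this means that $f$ and $g$ have a common iterate. In general $B$ may have smaller dimension than $X$, even for endomorphisms of $\C\P^3$ (see \cite{ds}, Example 1.4).

The second kind comes from algebraic groups. By a {\it torus bundle} we mean an algebraic principal bundle $Q\to A$ with group $T=(\C^*)^r$ over an abelian variety $A$, where $T$ or $A$ may be trivial. A surjective morphism $\Phi:Q\to Q$ is {\it affine} if $\Phi(tq)=\Phi_T(t)\Phi(q)$ for some isogeny $\Phi_T$ of $T$. It then induces on $A$ an isogeny followed by a translation. We say that $f$ and $g$ are {\it of affine type} if there are a torus bundle $Q$, a finite group $G$ of affine automorphisms of $Q$, and a birational map $Q/G\rat X$ under which $f$ and $g$ are induced by affine maps of $Q$. For $X=\C\P^1$ and degrees at least two, one obtains the three classical families.

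An {\it orbifold} is a pair $(U,\nu)$, where $U$ is a smooth quasi-projective variety and $\nu$ assigns to every prime divisor of $U$ a positive integer, equal to one for all but finitely many divisors. A rational map $f:U\rat U$ is a {\it covering map} of $(U,\nu)$ if it restricts to a finite surjective morphism $U\setminus Z'\to U\setminus Z$, where $Z$ and $Z'$ are closed subsets of codimension at least two, and
\begin{equation}\label{cov}
\nu(f(D))=e_f(D)\,\nu(D)
\end{equation}
for every prime divisor $D$ of $U$. Here $e_f(D)$ is the ramification index. Our first result shows that the orbifold form of the Ritt theorem holds in complete generality.

\begin{theorem}\label{t1}
Let $f$ and $g$ be commuting dominant rational self-maps of $X$. Then either they have a rank one factor, or there is an orbifold $(U,\nu)$, with $U$ birational to $X$, such that $f$ and $g$ are covering maps of $(U,\nu)$.
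\end{theorem}

Recall that the dynamical degrees of $f$ are the numbers
$$\lambda_i(f)=\lim_{n\to\infty}\big((f^n)^*H^i\cdot H^{k-i}\big)^{1/n},$$
where $H$ is an ample class on a smooth model of $X$. In particular, $\lambda_k(f)$ is the topological degree $\deg f$. The map $f$ has {\it large topological degree} if $\deg f>\lambda_{k-1}(f)$. For $k=1$ this is Ritt's condition $\deg f\geq2$.

\begin{theorem}\label{t2}
Let $f$ and $g$ be commuting dominant rational self-maps of $X$, and assume that some composition $f^a\circ g^b$ has large topological degree. Then either $f$ and $g$ have a rank one factor, or they are of affine type.
\end{theorem}

For maps preserving no fibration, Theorem \ref{t2} gives the classical alternative between a common iterate and an algebraic group. It also yields a higher-dimensional version of the main theorem of \cite{pa}.

The paper is organized as follows. In the second section, we study the action of $f$ and $g$ on divisorial valuations and prove a vanishing theorem for its cocycles. In the third section, we deduce Theorem \ref{t1}. In the fourth section, we prove Theorem \ref{t2}. In the fifth section, we give the two applications just mentioned.

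\section{Orbits of divisors}

Set $K=\C(X)$, $\N=\{0,1,\dots\}$, and $\one=(1,1)$. For $s=(a,b)\in\N^2$ write $f_s=f^a\circ g^b$. By a {\it divisor} we mean a divisorial valuation of $K$, that is, a prime divisor on some normal birational model of $X$. Restricting a divisor $D$ to the subfield $f_s^*K$, we obtain a divisor $f_s(D)$ and a ramification index $e(s,D)$. Each $f_s$ acts on divisors as a surjective map with finite fibers. Two divisors $D$, $D'$ belong to the same {\it orbit} if $f_s(D)=f_t(D')$ for some $s,t\in \N^2$. Throughout this section $O$ is a fixed orbit.

A {\it cocycle} on $O$ is a function $c$ on $\N^2\times O$, with values in an abelian group, such that
$$c(s+t,D)=c(s,D)+c(t,f_s(D)).$$
We call $c$ {\it finite} if $c(s,\cdot)$ has finite support for $s=(1,0)$ and $s=(0,1)$, and hence for all $s$. We call $c$ {\it trivial} if $c(s,D)=\Theta(D)-\Theta(f_s(D))$ for some function $\Theta$ with finite support.

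Let $\K$ be the direct limit of $K$ under the embeddings $f_s^*$. It is an algebraic extension of $K$, on which $\Z^2$ acts by automorphisms $\sigma^u$ with $\sigma^s|_K=f_s^*$ for $s\in\N^2$. Put $K_u=\sigma^uK$, so that $K_{u+s}\subset K_u$ for $s\in\N^2$.

A {\it thread} is a valuation ring $x$ of $\K$ whose restriction to $K$ belongs to $O$. We denote by $x_u\in O$ the restriction of $x$ to $K_u$, transported to $K$ by $\sigma^{-u}$. Thus $x_{u+s}=f_s(x_u)$. Every $D\in O$ equals $x_0$ for some thread. Since $\Z^2$ acts on threads, any statement about the position $0$ may be applied at any position $u$.

Let $\T$ be the set of $v\in\Z^2$ such that, for every $D\in O$, the set
\begin{equation}\label{trap}
\{x_{nv}:\ x_0=D,\ n\geq0\}
\end{equation}
is finite. Clearly $\T$ is closed under addition. Our aim is the following statement.

\begin{theorem}\label{van}
Either there is $v\neq0$ such that $v$ and $-v$ both belong to $\T$, or every finite cocycle on $O$ is trivial.
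\end{theorem}

We will often replace $K$ by a finite extension $M\subset\K$ such that $\sigma^sM\subset M$ for all $s\in \N^2$. We call such an extension {\it admissible}. It is the function field of another commuting pair with the same field $\K$, and $\sigma^rM\subset K$ for some $r\in\N^2$. The restriction $\rho$ of divisors from $M$ to $K$ has finite fibers, commutes with each $f_s$, and $\rho(E)=\rho(E')$ implies $f_r(E)=f_r(E')$. Hence $\rho^{-1}(O)$ is a single orbit, with the same threads and the same set $\T$. Moreover, a cocycle $c$ on $O$ is trivial as soon as its pull-back is trivial. Indeed, the corresponding function satisfies $\Theta(E)=c(r,\rho(E))+\Theta(f_r(E))$, so it is constant on the fibers of $\rho$.

We also use the following standard fact. If algebraic extensions $L_1,L_2\subset \K$ of a field $L_0$ are linearly disjoint over $L_0$, then two valuation rings of $L_1$ and $L_2$ which agree on $L_0$ have a common extension to $\K$. To see this, extend the first ring to an algebraic closure. The second is the pull-back of this extension by an $L_0$-embedding of $L_2$, and by linear disjointness this embedding extends to $L_1L_2$ as the identity on $L_1$.

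For a given $v\neq0$, let $K_{[a,b]}$ be the compositum of the fields $K_{nv}$ with $a\leq n\leq b$, where $a$ and $b$ may be infinite. The next lemma rests on the notion of limit degree from difference algebra \cite{co}. It is analogous to the passage to a tidy subgroup in the theory of Willis \cite{wi}.

\begin{lemma}\label{glue}
Let $v\neq0$. After replacing $K$ by an admissible extension, the following holds. For any threads $x,y$ with $x_0=y_0$ there is a thread which agrees with $x$ on $K_{[-\infty,0]}$ and with $y$ on $K_{[0,\infty]}$.
\end{lemma}

\begin{proof}
We have
$$[K_{[0,n+2]}:K_{[0,n+1]}]\leq[K_{[1,n+2]}:K_{[1,n+1]}]=[K_{[0,n+1]}:K_{[0,n]}].$$
So these degrees take a constant value $\delta$ for $n\geq n_0$. The field $M=K_{[0,n_0]}$ is admissible, and for all $a,b\geq0$
$$[K_{[-a,n_0+b]}:K_{[-a,n_0]}]=\delta^b=[K_{[0,n_0+b]}:M].$$
Therefore $M_{[-\infty,0]}$ and $M_{[0,\infty]}$ are linearly disjoint over $M$.
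\end{proof}

If the conclusion of Lemma \ref{glue} holds for $K$, we say that $K$ is {\it adapted} to $v$. It is then adapted to $-v$ as well.

A {\it $v$-path} is a sequence $D_0,\dots,D_n$ in $O$ such that each pair $(D_i,D_{i+1})$ has the form $(x_0,x_v)$ for some thread. If $v=t-s$ with $s,t\in\N^2$, this means that $D_i=f_s(E)$ and $D_{i+1}=f_t(E)$ for some divisor $E$. Each $f_r$ maps $v$-paths to $v$-paths.

Suppose that $K$ is adapted to $v$. Applying Lemma \ref{glue} repeatedly, we see that for any thread $x$ and any $v$-path with $D_0=x_0$ there is a thread $y$ which agrees with $x$ on $K_{[-\infty,0]}$ and satisfies $y_{iv}=D_i$. In particular, \eqref{trap} is then the set of divisors reachable from $D$ by $v$-paths.

\begin{lemma}\label{free}
Let $K$ be adapted to $v$. Then every sufficiently large $m$ has the following property. For any thread $x$, any $j\geq0$, and any $v$-path $D_0,\dots,D_n$ with $D_0=x_{j(\one+mv)}$, there is a thread $z$ such that
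$$z_0=x_0,\qquad z_{j(\one+mv)+iv}=D_i,\quad 0\leq i\leq n.$$
\end{lemma}

\begin{proof}
Put $\tau=\sigma^{\one}$. Each field $K_{[-a,0]}$ is finite over $K$, so it has degree $[K:\tau K]$ over its image under $\tau$. Hence $K_{[-\infty,0]}$ is finite over $\tau K_{[-\infty,0]}$. For $m\geq0$ set
$$L_0=\tau K_{[-\infty,m]},\qquad L_1=K_{[-\infty,0]}L_0,\qquad L_2=\tau K_{[-\infty,\infty]}.$$
The degree $[L_1:L_0]$ is finite and does not increase with $m$. For large $m$ it equals $[L_1L_2:L_2]$, so that $L_1$ and $L_2$ are linearly disjoint over $L_0$. Thus, if a thread $y$ agrees with $x$ on $\tau K_{[-\infty,m]}$, then some thread agrees with $x$ on $K_{[-\infty,0]}$ and with $y$ on $\tau K_{[-\infty,\infty]}$.

Now choose a thread $y$ which agrees with $x$ on $\tau^jK_{[-\infty,jm]}$ and follows the given path from the position $j(\one+mv)$. Applying shifts of the previous statement $j$ times, we obtain a thread $z$ which agrees with $x$ on $K_{[-\infty,0]}$ and with $y$ on $\tau^jK_{[-\infty,\infty]}$.
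\end{proof}

Write $D\approx D'$ if $f_r(D)=f_r(D')$ for some $r\in\N^2$. The maps $f_s$ induce bijections of $O/{\approx}$. So $\Z^2$ acts transitively on $O/{\approx}$, and $[x_u]=u\cdot[x_0]$ for every thread.

\begin{lemma}\label{cyc}
Let $v=t-s\neq0$, where $s,t\in\N^2$.

{\rm (a)} If the set \eqref{trap} is finite for one $D\in O$, then $v\in\T$.

{\rm (b)} If $\pm v\in\T$ and $K$ is adapted to $v$, then $O$ is a disjoint union of finite sets $W$ such that $f_s^{-1}(W)=f_t^{-1}(W)$.
\end{lemma}

\begin{proof}
We may assume that $K$ is adapted to $v$. Let $W$ be the finite set \eqref{trap}, and let $x$ be a thread with $x_0=D$. For all large $j$, distinct elements of $f_{j\one}(W)$ lie in distinct classes of $\approx$. The divisors $D_n=x_{j\one+nv}$, $n\geq0$, belong to $f_{j\one}(W)$, and $[D_n]=nv\cdot[D_0]$. Therefore the sequence $D_n$ is periodic.

By Lemma \ref{free}, every $v$-path starting at $D_{jm}$ stays in $f_{j\one}(W)$. Comparing classes, we see that such a path must be $D_{jm},D_{jm+1},\dots$. By periodicity, $D_{n+1}$ is the only successor of $D_n$, for every $n$. In particular, only finitely many divisors are reachable from $D_0=f_{j\one}(D)$. Any $D'\in O$ satisfies $f_r(D')=f_{j\one}(D)$ for some $r$ and some large $j$. Since $f_r$ preserves $v$-paths and has finite fibers, this proves (a).

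To prove (b), take any $D\in O$ and repeat the argument with the finite set $W=\{x_{nv}:x_0=D,\ n\in\Z\}$, for both $v$ and $-v$. The sequence $D_n$, $n\in\Z$, is periodic, and $D_{n+1}$ and $D_{n-1}$ are the only successor and the only predecessor of $D_n$. Hence the finite set $C=\{D_n\}$ satisfies $f_s^{-1}(C)=f_t^{-1}(C)$. The finite set $f_{j\one}^{-1}(C)$ contains $D$ and has the same property. Sets with this property are closed under intersections and differences, so the minimal non-empty ones form the required partition.
\end{proof}

The next lemma says that irrational directions are expansive, in a sense modeled on that of Boyle and Lind \cite{bl}.

\begin{lemma}\label{irr}
Let $\ell$ be a real linear form which is injective on $\Z^2$ and positive on $\N^2\setminus\{0\}$. Then there are $v,v'\in\Z^2$, with $\ell(v)>0>\ell(v')$, having the following property. For every $u\in\Z^2$ and all sufficiently large $m$, the field $K_{u-mv}$ is contained in the compositum of the fields $K_{-nv'}$, $n\geq0$. This property passes to admissible extensions of $K$.
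\end{lemma}

\begin{proof}
We first show that there is a finite set $F\subset\{\ell>0\}$ such that $K$ lies in the compositum of the fields $K_w$, $w\in F$. Otherwise, as $K$ is finitely generated, no $K_u$ lies in the compositum of the $K_w$ with $\ell(w)>\ell(u)$. Starting with $K_{n\one}$, adjoin the fields $K_u$, $u\in\{0,\dots,n-1\}^2$, in order of decreasing $\ell(u)$. Each step gives a strictly larger subfield of $K$. Hence $2^{n^2}\leq(\deg f\deg g)^n$ for all $n$, which is false.

The line $\ell=0$ contains a ray in the open second quadrant. Choose $v$ and $v'=(-a,b)$ with $\ell(v)>0>\ell(v')$, each making an angle less than $\varepsilon$ with this ray. Put $\ell'(q)=bq_1+aq_2$. For small $\varepsilon$ we have $a,b>0$ and $\ell'\geq c|v'|$ on $F$, where $c>0$ does not depend on $\varepsilon$. Also $|\ell'(v)|\leq2\varepsilon|v||v'|$.

Start with the point $u-mv$, and repeatedly replace each point $q$ with $\ell'(q)<ab$ by the points of $q+F$. This process stops after at most $2\varepsilon m|v|/c+O(1)$ rounds, where $O(1)$ is independent of $m$. The field $K_{u-mv}$ lies in the compositum of the fields $K_q$ over the final points $q$. If $\varepsilon$ was chosen small enough in terms of $\ell$ and $F$, and $m$ is large, then all these points have $q_1\geq0$. For such a point put $n=\lfloor q_1/a\rfloor$. Then $q_1-na\geq0$ and $q_2+nb\geq(\ell'(q)-ab)/a\geq0$. Thus $q+nv'\in\N^2$, and $K_q\subset K_{-nv'}$.

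The last assertion follows from the inclusions $K\subset M\subset K_{-r}$.
\end{proof}

\begin{lemma}\label{dir}
Assume that $\N^2\subset\T$ and $\T\cap(-\T)=\{0\}$. Then there is $v$ such that neither $v$ nor $-v$ belongs to $\T$.
\end{lemma}

\begin{proof}
Otherwise $\T$ is the non-negative cone of a total order on $\Z^2$. So there is a real linear form $\ell\neq0$ such that
$$\Z^2\cap\{\ell>0\}\subset\T\subset\{\ell\geq0\}.$$
In particular, $\ell(\one)>0$.

Suppose first that $\ell$ is not injective on $\Z^2$. Then there is $v\notin\T$ with $\ell(v)=0$. Let $K$ be adapted to $v$, and let $m$ be as in Lemma \ref{free}. The vectors $w=\one+mv$ and $w'=w+v$ belong to $\T$. Hence, for a fixed $D\in O$, the set
$$W=\{y_{aw+bw'}:\ y_0=D,\ a,b\geq0\}$$
is finite. By Lemma \ref{cyc}(a), there is $N$ such that from every element of $W$ some $v$-path leaves $W$ in at most $N$ steps. Take a thread $x$ with $x_0=D$. Since $x_{Nw}\in W$, Lemma \ref{free} gives a thread $z$ with $z_0=D$ and $z_{Nw+nv}\notin W$ for some $0\leq n\leq N$. This is impossible, because $Nw+nv=(N-n)w+nw'$.

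Suppose now that $\ell$ is injective on $\Z^2$. Let $v\in\T$ and $v'\notin\T$ be given by Lemma \ref{irr}, and let $K$ be adapted to $v'$. For a fixed $D\in O$, the set
$$W=\{y_{nv+s}:\ y_0=D,\ n\geq0,\ s\in\N^2\}$$
is finite. As before, from every element of $W$ some $v'$-path leaves $W$ in at most $N$ steps. Choose $r$ with $r+nv'\in\N^2$ for $0\leq n\leq N$. Then choose $m\geq0$ such that $K_{-mv}$ lies in the compositum $L$ of the fields $K_{r-nv'}$, $n\geq0$.

Take a thread $x$ with $x_{-mv}=D$. Since $x_r\in W$, there is a thread $z$ which agrees with $x$ on $L$ and satisfies $z_{r+nv'}\notin W$ for some $0\leq n\leq N$. But $z_{-mv}=D$, and therefore $z_{r+nv'}\in W$. This is a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{van}.}
Assume that $\T\cap(-\T)=\{0\}$, and let $c$ be a finite cocycle. Let $\Sigma\subset\Z^2$ be the stabilizer of a point of $O/{\approx}$.

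{\it Case 1: $\Sigma$ has rank at most one.} There are a non-zero homomorphism $\ell:\Z^2\to\Z$ vanishing on $\Sigma$, and a function $\eta:O\to\Z$, such that $\eta(f_s(D))=\eta(D)+\ell(s)$. Changing signs if necessary, we may choose $r\in\N^2$ with $\ell(r)>0$. Put
$$\Theta(D)=\sum_{n\geq0}c(r,f_{nr}(D)).$$
The sum is finite, and it equals $c(nr,D)$ for large $n$. In the identity
$$c(s,D)+c(nr,f_s(D))=c(nr,D)+c(s,f_{nr}(D))$$
the last term vanishes for large $n$. Thus $c(s,D)=\Theta(D)-\Theta(f_s(D))$.

The set $W_j=\{D:\eta(D)=j,\ \Theta(D)\neq0\}$ is finite for every $j$, and it is empty for large $j$. Let $v=t-s$ be a non-zero element of $\ker\ell$, with $s,t\in\N^2$. For all sufficiently negative $j$, any thread with $\eta(x_0)=j$ satisfies $c(s,x_{-s})=c(t,x_{-s})=0$. Hence $\Theta(x_0)=\Theta(x_v)$, and $W_j$ is closed under $v$-paths and $(-v)$-paths. If such a $W_j$ were non-empty, Lemma \ref{cyc}(a) would give $\pm v\in\T$. Therefore $\Theta$ has finite support.

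{\it Case 2: $\Sigma$ has rank two.} For every $D\in O$, some $f_r(D)$ is periodic under both $f$ and $g$. Since $f_r$ has finite fibers, $D$ has finitely many images $f_s(D)$. Thus $\N^2\subset\T$. Choose $v$ as in Lemma \ref{dir}, and let $K$ be adapted to $v$. By Lemma \ref{cyc}(a), from any element of $O$ one can leave any finite set by a $v$-path, and also by a $(-v)$-path.

For a thread $x$ and $u,u'\in\Z^2$ put
$$c_x(u,u')=c(r-u,x_u)-c(r-u',x_{u'}),$$
where $r$ is any vector with $r-u,\ r-u'\in\N^2$. This value depends only on $u'-u$, $x_u$, and $x_{u'}$. Moreover,
$$c_x(u,u')+c_x(u',u'')=c_x(u,u''),\qquad c_x(u,u+s)=c(s,x_u).$$
Let $W$ be a finite set which is mapped into itself by $f$ and $g$, and which contains the supports of $c((1,0),\cdot)$ and $c((0,1),\cdot)$. If $f_s(E)\notin W$, then $c(s,E)=0$. Comparing $u$ and $u'$ with a position below both of them, we get
\begin{equation}\label{out}
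c_x(u,u')=0\qquad\text{whenever } x_u,\,x_{u'}\notin W.
\end{equation}

Given $D\in O$, choose threads $x,y$ with $x_0=y_0=D$ and integers $n,n'\geq0$ such that $x_{-nv}\notin W$ and $y_{n'v}\notin W$. Gluing $x$ and $y$ by Lemma \ref{glue} and applying \eqref{out}, we obtain
$$c_x(0,-nv)=c_y(0,n'v).$$
So this common value depends on $D$ only. Denote it by $\Theta(D)$. It vanishes for $D\notin W$.

For any thread $x$ there is a thread $z$ with $z_0=x_0$, $z_v=x_v$, and $z_{nv}\notin W$ for some $n\geq1$. Hence
$$c_x(0,v)=c_z(0,nv)-c_z(v,nv)=\Theta(x_0)-\Theta(x_v).$$
Thus the finite cocycle $c'(s,D)=c(s,D)-\Theta(D)+\Theta(f_s(D))$ satisfies $c'_x(u,u+v)=0$ for all $x$ and $u$. It follows that $c'_x(0,s)=c'_x(v,v+s)$, that is, $c'(s,\cdot)$ is constant along $v$-paths. From any divisor some $v$-path leaves the support of $c'(s,\cdot)$. Therefore $c'=0$. \qed

\section{Orbifolds and commuting maps}

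We will use the following theorem of Bell, Moosa, and Topaz \cite{bmt}, which generalizes a result of Cantat \cite{ca}.

\begin{theorem}\label{bmt}
Let $\psi_1,\psi_2:V\to Y$ be dominant morphisms of irreducible complex varieties. Assume that for infinitely many hypersurfaces of $Y$, not necessarily irreducible, the scheme-theoretic preimages under $\psi_1$ and $\psi_2$ coincide. Then $\varphi\circ\psi_1=\varphi\circ\psi_2$ for some non-constant rational function $\varphi$ on $Y$. \qed
\end{theorem}

We may assume that $X$ is normal. Let $\mathcal H$ be the set of prime divisors lying on $X$. The idea of treating $\mathcal H$ as an almost invariant set of valuations comes from the work of Cantat and de Cornulier on birational groups \cite{cc}.

\begin{lemma}\label{triv}
Assume that $f$ and $g$ have no rank one factor, and that $O\cap\mathcal H$ is infinite. Then every finite cocycle on $O$ is trivial.
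\end{lemma}

\begin{proof}
By Theorem \ref{van}, it suffices to rule out a non-zero $v=t-s$ with $\pm v\in\T$. Let $M$ be an admissible extension adapted to such a $v$, and let $Y$ be the normalization of $X$ in $M$. By Lemma \ref{cyc}(b), the orbit $\rho^{-1}(O)$ is a disjoint union of finite sets $W$ with $f_s^{-1}(W)=f_t^{-1}(W)$. Infinitely many of them contain a prime divisor lying on $Y$. For each of these, let $Y_W$ be the union of the members of $W$ that lie on $Y$.

Choose a dense open set $V\subset Y$ on which $f_s$ and $f_t$ are \'etale morphisms to $Y$. The two preimages of $Y_W$ in $V$ are reduced and have the same components. By Theorem \ref{bmt}, there is a non-constant $\varphi\in M$ with $\sigma^s\varphi=\sigma^t\varphi$. For a suitable $r$, the function $\sigma^r\varphi$ belongs to $K$ and satisfies \eqref{one}. This is a contradiction.
\end{proof}

A set of divisors is {\it totally invariant} under a map if it coincides with its preimage.

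\begin{lemma}\label{fin}
Let $U$ be a smooth quasi-projective variety and $\psi:U\rat U$ a dominant rational map. The set of prime divisors of $U$ is totally invariant under $\psi$ if and only if $\psi$ restricts to a finite surjective morphism $U\setminus Z'\to U\setminus Z$, with $Z,Z'$ closed of codimension at least two.
\end{lemma}

\begin{proof}
Let $U'\to U$ be the normalization of $U$ in the field extension defined by $\psi$. The prime divisors of $U'$ are exactly the preimages of those of $U$. So total invariance means that the birational map $U'\rat U$ induced by the equality of function fields is an isomorphism in codimension one. In this case we take for $Z$ the image in $U$ of the set where this map is not a local isomorphism. The converse is clear.
\end{proof}

In particular, a composition of covering maps is a covering map.

\vskip 0.2cm

\noindent{\it Proof of Theorem \ref{t1}.}
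Assume that there is no rank one factor. Each of $f$ and $g$ restricts to a finite \'etale morphism between dense open subsets of $X$. Hence there is a finite set $\mathcal B$ of divisors such that, for $D\notin\mathcal B$ and $s\in\{(1,0),(0,1)\}$, we have $D\in\mathcal H$ if and only if $f_s(D)\in\mathcal H$, and $e(s,D)=1$ whenever $D\in\mathcal H$.

An orbit which meets $\mathcal H$ but not $\mathcal B$ is contained in $\mathcal H$, and $e\equiv1$ on it. We keep every such orbit, and set $\nu=1$ on it. Of the finitely many orbits $O$ which meet $\mathcal B$, we keep those for which $O\cap\mathcal H$ is infinite.

Let $O$ be one of the latter orbits, and let $\chi$ be the characteristic function of $\mathcal H$. The cocycle $\chi(D)-\chi(f_s(D))$ is finite, so it is trivial by Lemma \ref{triv}. Therefore $\chi$ is constant on $O$ outside a finite set, and $O\setminus\mathcal H$ is finite. It follows that $e$, viewed as a cocycle with values in the multiplicative group $\Q_{>0}$, is finite on $O$. Applying Lemma \ref{triv} again, we find $\nu:O\to\Q_{>0}$, equal to one outside a finite set, such that
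$$\nu(f_s(D))=e(s,D)\,\nu(D).$$

For $D\in O$, the union $S$ of all the sets $f_s^{-1}(D)$ is infinite. Indeed, $f^{-1}(S)$ and $g^{-1}(S)$ are contained in $S$. If $S$ were finite, both would equal $S$ by surjectivity, and then $S=O$. Consequently,
\begin{equation}\label{dev}
\nu(D)=e(s,E)\quad\text{for some } s \text{ and } E \text{ with } f_s(E)=D.
\end{equation}
In particular, $\nu(D)$ is an integer.

The union $\mathcal D$ of the orbits we have kept is totally invariant under $f$ and $g$, and it differs from $\mathcal H$ by a finite set. Choose a smooth projective model dominating $X$ on which all members of $\mathcal D$ appear. Remove from it the finitely many prime divisors not in $\mathcal D$. We obtain a variety $U$ whose set of prime divisors is $\mathcal D$. By Lemma \ref{fin}, $f$ and $g$ are covering maps of $(U,\nu)$. \qed

\vskip 0.2cm

For an orbifold $(U,\nu)$, let $U^\circ$ be the complement of the divisors with $\nu>1$. The {\it fundamental group} $\Gamma$ of $(U,\nu)$ is the quotient of $\pi_1(U^\circ)$ by the relations $\mu_D^{\nu(D)}=1$, where $\mu_D$ is a meridian around $D$. It is finitely generated, and it does not change if a closed subset of codimension at least two is removed from $U$.

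By \eqref{cov} and purity of the branch locus, a covering map $\psi$ is an unramified covering over $U^\circ\setminus Z$. It induces an injective endomorphism $\psi_*$ of $\Gamma$, defined up to conjugation, whose image has index $\deg\psi$. For the orbifold constructed above, $\mu_D$ has order exactly $\nu(D)$ in $\Gamma$. Indeed, by \eqref{dev} its monodromy in some covering map $f_s$ has a cycle of length $\nu(D)$.

\section{Case of large topological degree}

We first show that large topological degree forces $\Gamma$ to be virtually nilpotent. The proof combines the classical growth argument for expanding maps (see \cite{gr}) with the length--area method of Briend and Duval. We use two known results.

First, let $h$ be a rational self-map of a projective manifold, of large topological degree $\delta$. There is a probability measure $\mu$, giving no mass to proper algebraic subsets, such that for every point $p$ outside a pluripolar set the normalized counting measures on $h^{-n}(p)$ converge to $\mu$ (\cite{gu}, Theorems 2.1 and 3.1).

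Second, for discs $\Delta'\Subset\Delta$ there is a constant $c$ such that every holomorphic map $\phi:\Delta\to\C\P^N$ satisfies $({\rm diam}\,\phi(\Delta'))^2\leq c\;{\rm area}\,\phi(\Delta)$, where the area is counted with multiplicity (\cite{bd}, Appendix).

\begin{lemma}\label{nil}
Let $h$ be a covering map of $(U,\nu)$ of large topological degree. Then $\Gamma$ is virtually nilpotent. If $\nu\equiv1$, then all eigenvalues of $h^*$ on $H^1(U,\C)$ have modulus greater than one.
\end{lemma}

\begin{proof}
Let $\overline U\subset\C\P^N$ be a smooth compactification of $U$. Put $\delta=\deg h$, and fix $\lambda$ with $\lambda_{k-1}(h)<\lambda<\delta$. Let $C$ be the intersection of $\overline U$ with $k-1$ hyperplanes, and let $p\in C\cap U^\circ$. For almost every choice of $(C,p)$ the following conditions hold:
\begin{itemize}
\item $C$ is smooth, and $\pi_1(C\cap U^\circ)\to\pi_1(U^\circ)$ is onto, by the Lefschetz theorem;
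\item $C$ avoids the set $Z$ associated with each covering map $h^n$;
\item the area of $h^{-n}(C\cap U^\circ)$ is $O(\lambda^n)$;
\item the preimages of $p$ equidistribute to $\mu$.
\end{itemize}

Choose finitely many loops at $p$ in $C\cap U^\circ$, closed under inversion, which generate $\pi_1(U^\circ)$. Divide each loop into finitely many arcs, each contained in a disc $\Delta'\Subset\Delta\subset C\cap U^\circ$. The $\delta^n$ lifts of $\Delta$ under $h^n$ have total area $O(\lambda^n)$. By the length--area estimate and the Cauchy--Schwarz inequality, the diameters of the $\delta^n$ lifts of each chosen loop have sum $O((\lambda\delta)^{n/2})$. Every loop permutes the fiber $h^{-n}(p)$. Hence, for a product of at most $R$ chosen loops, the average diameter of a lift is $O(R\kappa^{-n})$, where $\kappa=(\delta/\lambda)^{1/2}>1$.

Take coordinate balls $B'\Subset B\Subset U^\circ$ with $\mu(B')>0$. For large $n$, at least $\mu(B')\delta^n/2$ points of $h^{-n}(p)$ lie in $B'$. We conclude that for large $n$:
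\begin{itemize}
\item[($\star$)] every product of at most $R$ chosen loops has a lift under $h^n$ which starts in $B'$ and has diameter $O(R\kappa^{-n})$.
\end{itemize}
Thus there is $\varepsilon>0$ such that for $R\leq\varepsilon\kappa^n$ this lift lies in $B$.

Suppose that two loops $\gamma,\gamma'$ have lifts in $B$ with the same initial point and the same terminal point. These lifts form a loop in $B$, whose image under $h^n$ is $\gamma\gamma'^{-1}$. So $\gamma=\gamma'$ in $\Gamma$. Therefore the ball of radius $\varepsilon\kappa^n$ in $\Gamma$ has at most $\delta^{2n}$ elements. Hence $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{gr}.

Now let $\nu\equiv1$. By \cite{de}, $H^1(U,\C)$ is the direct sum of the space of logarithmic $1$-forms and the conjugate of the space of holomorphic $1$-forms on $\overline U$. Both spaces are preserved by $h^*$. So for every eigenvalue $\xi$, after replacing $\xi$ by $\bar\xi$ if necessary, there is a closed holomorphic form $\omega$ on $U$ with $h^*\omega=\xi\omega$ which has a non-zero period along one of the chosen loops $\gamma$. For the lifts $\gamma_n$ given by ($\star$) we have
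$$\int_\gamma\omega=\xi^n\int_{\gamma_n}\omega.$$
The last integral tends to zero, since $\omega$ has a primitive on $B$. Thus $|\xi|>1$.
\end{proof}

Next we attach a torus bundle to a variety. The construction is a two-step version of Hain's higher Albanese map \cite{ha}. Toric fibrations over abelian varieties also appear, for polarized endomorphisms of log Calabi--Yau pairs, in \cite{myy}. Below, $W_2$ refers to the weight filtration of Deligne's mixed Hodge structure \cite{de}. By the Albanese map of a smooth variety we mean the restriction of the Albanese map of a smooth compactification.

\begin{lemma}\label{alb}
Let $P$ be a smooth quasi-projective variety whose Albanese map $\alpha:P\to A$ is dominant. Then there are a torus bundle $Q\to A$ and a lift $\beta:P\to Q$ of $\alpha$ with the following properties.

{\rm (a)} Let $\psi:P\rat P$ be a dominant rational map which is a morphism outside a subset of codimension at least two. Then $\beta\circ\psi=\psi_Q\circ\beta$ for a morphism $\psi_Q:Q\to Q$ which is equivariant with respect to an endomorphism $\psi_T$ of $T$.

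{\rm (b)} The map $\beta$ induces a surjection on $\pi_1$ and an isomorphism on $H^1(\cdot,\Q)$.

{\rm (c)} The map $\beta^*:W_2H^2(Q,\Q)\to H^2(P,\Q)$ is injective.
\end{lemma}

\begin{proof}
Let $\overline P$ be a smooth compactification with normal crossing boundary. As $\alpha:\overline P\to A$ is onto, $\alpha^*$ is injective on $H^2(A,\Q)$. It is an isomorphism on $\Pic^0$, and hence it is injective on $\Pic(A)$.

Let $\Lambda(P)$ be the group of isomorphism classes of pairs $(L,\tau)$, where $L\in\Pic(A)$ and $\tau$ is a trivialization of $\alpha^*L$ on $P$. Taking the divisor of $\tau$ on $\overline P$ embeds $\Lambda(P)$ into the group of boundary divisors. Choose a basis $(L_i,\tau_i)$, $1\leq i\leq r$, of $\Lambda(P)$. Let $Q$ be the fiber product over $A$ of the bundles $L_i$ with their zero sections removed, and let $\beta=(\tau_1,\dots,\tau_r)$.

Every unit on a torus is a constant multiple of a character. So $\Lambda(Q)$ is freely generated by the tautological trivializations of the $L_i$, and $\beta^*:\Lambda(Q)\to\Lambda(P)$ is an isomorphism.

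A map $\psi$ as in (a) induces a morphism $\psi_A$ of $A$. Since trivializations extend across subsets of codimension two, $\psi$ also induces the endomorphism $(L,\tau)\mapsto(\psi_A^*L,\psi^*\tau)$ of $\Lambda(P)$. Writing this endomorphism in the chosen basis gives $\psi_Q$.

Let $m$ be a prime. The map $\Pic(A)\to\Pic(Q)$ is onto. So by Kummer theory a class in $H^1(Q,\Z/m)$ is given by a bundle $L\in\Pic(A)$ and a trivialization $\tau$ of $L^m$ on $Q$. If this class vanishes on $P$, then $\beta^*\tau$ is the $m$th power of a trivialization of $\alpha^*L$. That trivialization comes from $\Lambda(Q)$, so the class is zero. Hence $H_1(P,\Z)\to H_1(Q,\Z)$ is onto. Since $\pi_1(Q)$ is nilpotent, $\pi_1(P)\to\pi_1(Q)$ is onto.

By the Gysin sequence, $b_1(P)-b_1(A)$ is the rank of the group of homologically trivial boundary divisors. This is the rank of the subgroup of $\Lambda(P)$ where $L\in\Pic^0(A)$. The same formula holds for $Q$, so $b_1(P)=b_1(Q)$. This proves (b).

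Compactifying $Q$ by a $(\C\P^1)^r$-bundle, we see that $W_2H^2(Q,\Q)$ is the image of $H^2(A,\Q)$. Suppose that a class $\xi\in H^2(A,\Q)$ vanishes on $P$. Then on $\overline P$ it is a combination of boundary classes. Thus $\xi$ has type $(1,1)$, and a non-zero multiple of $\xi$ equals $c_1(L)$, where $\alpha^*L$ has the same integral class as a boundary divisor. After twisting $L$ by an element of $\Pic^0(A)$, it becomes trivial on $P$, and hence on $Q$. So $\xi$ vanishes on $Q$.
\end{proof}

Call an affine map of a torus bundle {\it expanding} if its eigenvalues on $H_1(A,\C)$ and on $H_1(T,\C)$ have modulus greater than one. Note that every affine map is finite and \'etale.

\begin{lemma}\label{exp}
Let $\Phi$ be an expanding affine map of $Q$, and let $Z\subset Q$ be a closed algebraic subset with $\Phi^{-1}(Z)\subset Z$. Then $Z$ is empty or $Z=Q$.
\end{lemma}

\begin{proof}
The decreasing sequence $\Phi^{-n}(Z)$ stabilizes. As $\Phi$ is onto, $Z=\Phi^{-n}(Z)$ for all $n$. So $Z$ is invariant under the kernels of all $\Phi_T^n$, whose union is Zariski dense in $T$. Thus $Z$ is the preimage of a closed subset of $A$. In the same way, this subset is invariant under all translations of $A$.
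\end{proof}

We need two more known results. The first is due to Nori (\cite{no}, Lemma 1.5). Let $\beta:P\to Q$ be a dominant morphism of smooth varieties with connected general fiber $F$. If, outside a subset of codimension at least two in $Q$, every fiber contains a point at which $\beta$ is smooth, then $\pi_1(F)\to\pi_1(P)\to\pi_1(Q)$ is exact.

The second follows from the product formula of Dinh and Nguy\^en (\cite{dn}, Theorem 1.1). Let $h$ be semiconjugate to $h'$ by a dominant rational map from a variety of dimension $k$ to one of dimension $l$. If $l=k$, then $h$ and $h'$ have the same dynamical degrees. If $l<k$, then $\lambda_{k-1}(h)\geq\deg h'$.

\begin{theorem}\label{str}
Let $P$ be a smooth quasi-projective variety with torsion-free nilpotent fundamental group $\Gamma$. Assume that the orbifold $(P,\nu\equiv1)$ has a covering map $h$ of large topological degree. Then the Albanese map of $P$ is dominant, and the map $\beta:P\to Q$ of Lemma \ref{alb} is birational.
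\end{theorem}

\begin{proof}
{\it Step 1: $\alpha$ and $\beta$ are dominant.} The eigenvalues of $h_*$ on the quotients of the lower central series of $\Gamma$ are products of its eigenvalues on $H_1(P,\C)$. By Lemma \ref{nil}, they have modulus greater than one. Since $\Gamma$ maps onto $\pi_1(A)$, the induced map $h_A$ is affine and expanding.

Let $Z$ be the closure of $\alpha(P)$. The pull-back of the covering $h_A$ to $P$ is connected, again because $\Gamma$ maps onto $\pi_1(A)$. Hence $h_A^{-1}(Z)$ is irreducible. It contains $Z$ and has the same dimension, so it equals $Z$. By Lemma \ref{exp}, $Z=A$.

Thus Lemma \ref{alb} applies. Since $\Gamma$ maps onto $\pi_1(Q)$, the same argument shows that $h_Q$ is affine and expanding, and that $\beta$ is dominant.

{\it Step 2: the general fiber $F$ of $\beta$ is connected, and $\pi_1(F)$ maps onto the kernel $\Gamma'$ of $\Gamma\to\pi_1(Q)$.} Let $q:Q_1\to Q$ be the normalization of $Q$ in the algebraic closure of $\C(Q)$ in $\C(P)$. Then $\beta$ factors through $Q_1$, and $h$ induces a finite map $h_1:Q_1\to Q_1$ with $q\circ h_1=h_Q\circ q$. The fiber product of $q$ and $h_Q$ is a connected \'etale covering of $Q_1$, since $\pi_1(Q_1)\to\pi_1(Q)$ is onto. Hence it is irreducible, and $(h_1,q)$ maps $Q_1$ onto it.

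Call a prime divisor $D$ of $Q$ {\it good} if every prime divisor of $Q_1$ above $D$ is dominated by a prime divisor of $P$ which has multiplicity one in $\beta^*D$. All but finitely many prime divisors are good.

Suppose that a component $D'$ of $h_Q^{-1}(D)$ is good, and let $D_1\subset Q_1$ lie above $D$. By the surjectivity of $(h_1,q)$, we have $D_1=h_1(D_1')$ for some $D_1'$ above $D'$. Let $E'\subset P$ dominate $D_1'$ and have multiplicity one in $\beta^*D'$. Then $h(E')$ is a prime divisor of $P$ dominating $D_1$. Since $h_Q$ is \'etale, it has multiplicity one in $\beta^*D$. Thus $D$ is good.

It follows that the union $Z$ of the divisors which are not good satisfies $h_Q^{-1}(Z)\subset Z$. By Lemma \ref{exp}, it is empty. In particular, $q$ is unramified in codimension one, and so it is \'etale. As it is surjective on $\pi_1$, it is an isomorphism. Hence $F$ is connected, and Nori's lemma applies.

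{\it Step 3: $\Gamma'$ is trivial.} We use cohomology with rational coefficients. Since $Q$ is aspherical, the homotopy fiber of $\beta$ has fundamental group $\Gamma'$. By Lemma \ref{alb}(b) and the Serre exact sequence, transgression is an isomorphism
$${\rm Hom}(\Gamma',\Q)^{\Gamma}\ \longrightarrow\ \mathcal K=\ker\big(H^2(Q)\to H^2(P)\big).$$
Consider the morphisms of mixed Hodge structures
$$\beta^*:H^2(Q)=H^2(Q,{\rm pt})\to H^2(P,F),\qquad \partial:H^1(F)\to H^2(P,F).$$
If $\zeta\in\mathcal K$ is the transgression of $\xi$, then $\beta^*\zeta=\partial(\xi|_{\pi_1(F)})$. The map $\partial$ is injective, because $H^1(P)=\beta^*H^1(Q)$ restricts to zero on $F$. By Step 2, $\xi|_{\pi_1(F)}\neq0$ whenever $\xi\neq0$. Therefore $\beta^*$ embeds $\mathcal K$ into $\partial H^1(F)$, whose weights are at most two. Thus $\mathcal K\subset W_2H^2(Q)$, and $\mathcal K=0$ by Lemma \ref{alb}(c).

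On the other hand, if $\Gamma'\neq1$, then ${\rm Hom}(\Gamma',\Q)$ is a non-zero vector space on which $\Gamma$ acts unipotently. It then contains a non-zero invariant vector. Hence $\Gamma'=1$.

{\it Step 4.} We have shown that $\Gamma\cong\pi_1(Q)$. Therefore
$$\deg h=[\Gamma:h_*\Gamma]=\deg h_Q.$$
If $\dim Q<\dim P=k$, this gives $\lambda_{k-1}(h)\geq\deg h$, contrary to the hypothesis. So $\beta$ is generically finite. As its general fiber is connected, it is birational.
\end{proof}

\noindent{\it Proof of Theorem \ref{t2}.}
Assume that there is no rank one factor. Let $(U,\nu)$ be the orbifold constructed in the proof of Theorem \ref{t1}, and let $\Gamma$ be its fundamental group. The composition $h=f^a\circ g^b$ of large topological degree is a covering map. So by Lemma \ref{nil}, $\Gamma$ has a torsion-free nilpotent normal subgroup of some finite index $m$.

Let $\Gamma_0$ be the subgroup generated by all $m$th powers in $\Gamma$. It is normal, torsion-free, and nilpotent. It is mapped into itself by every endomorphism of $\Gamma$. The group $G=\Gamma/\Gamma_0$ is finitely generated, virtually nilpotent, and of finite exponent, so it is finite.

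Let $P$ be the smooth locus of the normalization of $U$ in the Galois covering defined by $\Gamma_0$. The meridian $\mu_D$ has order $\nu(D)$ in $\Gamma$, and hence also in $G$. Therefore $P\to U$ has ramification index $\nu(D)$ above each $D$, and $\pi_1(P)=\Gamma_0$.

Since $f_*$ and $g_*$ preserve $\Gamma_0$, the maps $f$, $g$, and $h$ lift to rational self-maps of $P$. The prime divisors of $P$ are exactly the divisorial valuations above those of $U$. Thus, by Lemma \ref{fin} and \eqref{cov}, the lifts are covering maps of $(P,\nu\equiv1)$. The lift of $h$ has large topological degree.

By Theorem \ref{str}, $P$ is birational to a torus bundle $Q$. By Lemma \ref{alb}(a), the lifts of $f$ and $g$ and the elements of $G$ become morphisms of $Q$, equivariant with respect to endomorphisms of $T$. They are dominant, and hence affine. Finally, $Q/G$ is birational to $X$. \qed

\section{Equivalence and semiconjugacy}

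Call $f$ {\it primitive} if $\C(X)$ has no subfield containing $\C$ which is mapped into itself by $f^*$ and has transcendence degree strictly between $0$ and $k$. We say that a single map $f$ is of affine type if the pair $f,f$ is.

\begin{corollary}\label{prim}
Let $f$ be a primitive map of large topological degree, and let $g$ be a dominant rational map commuting with $f$. Then either $f^m=g^n$ for some $m\geq0$ and $n\geq1$, or $f$ and $g$ are of affine type, with $Q$ a torus or an abelian variety.
\end{corollary}

\begin{proof}
Suppose that \eqref{one} holds, and put $v=(a-c,b-d)$. The subfield of $K$ fixed by $\sigma^v$ is mapped into itself by $f^*$ and is larger than $\C$. By primitivity, $K$ is algebraic over it. So each element of $K$ has a finite orbit under $\sigma^v$, and some power of $\sigma^v$ is the identity. Since $\deg f>1$, the resulting relation has the form $f^m=g^n$ with $m\geq0$ and $n\geq1$.

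Otherwise Theorem \ref{t2} applies. The field $\C(A)^G$ is mapped into itself by $f^*$. Hence $\dim A$ is $0$ or $k$.
\end{proof}

Following \cite{pa}, we call $f:X\rat X$ and $f':X'\rat X'$ {\it mutually semiconjugate} if there are dominant rational maps $\phi:X\rat X'$ and $\phi':X'\rat X$ such that
$$\phi\circ f=f'\circ\phi,\qquad \phi'\circ f'=f\circ\phi'.$$
If $f=u\circ w$, where $w:X\rat Y$ and $u:Y\rat X$ are dominant and generically finite, then $w\circ u$ is an {\it elementary transformation} of $f$. Maps joined by a chain of elementary transformations are {\it equivalent}, and equivalent maps are mutually semiconjugate. In dimension one, the converse holds outside the class of Latt\`es maps \cite{pa}.

\begin{corollary}
Let $f$ be a primitive map of large topological degree which is not of affine type. Then every dominant rational map mutually semiconjugate to $f$ is equivalent to $f$.
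\end{corollary}

\begin{proof}
As in \cite{pa}, we use the fact that $g=\phi'\circ\phi$ commutes with $f$. By Corollary \ref{prim}, $f^m=g^n$ for some $m\geq0$ and $n\geq1$. Put $M=\phi^*\C(X')$. Then
$$f^*M\subset M,\qquad (f^m)^*K\subset g^*K\subset M\subset K.$$
Let $M_i$ be the compositum of $M$ and $(f^i)^*K$. We have $M_0=K$, $M_m=M$, and
$$f^*M_i\subset M_{i+1}\subset M_i.$$
These two inclusions show that the map induced by $f$ on a model of $M_{i+1}$ is an elementary transformation of the map induced on a model of $M_i$. For $i=0$ the induced map is $f$, and for $i=m$ it is $f'$.
\end{proof}

Theorem \ref{t1} requires no assumption on degrees. However, our identification of the orbifold does use large topological degree, and we leave the following question open.

\begin{problem}
Does Corollary \ref{prim} remain true for every primitive map $f$ with $\deg f\geq2$?
\end{problem}

\begin{thebibliography}{99}

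\bibitem{bmt} J. Bell, R. Moosa, A. Topaz, {\it Invariant hypersurfaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{bl} M. Boyle, D. Lind, {\it Expansive subdynamics}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{bd} J.-Y. Briend, J. Duval, {\it Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\P^k(\C)$}, Publ. Math. IH\'ES 93 (2001).

\bibitem{ca} S. Cantat, {\it Invariant hypersurfaces of endomorphisms of compact complex manifolds}, Math. Res. Lett. 17 (2010).

\bibitem{cc} S. Cantat, Y. de Cornulier, {\it Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{co} R. Cohn, {\it Difference algebra}, Interscience, 1965.

\bibitem{de} P. Deligne, {\it Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).

\bibitem{dn} T.-C. Dinh, V.-A. Nguy\^en, {\it Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).

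\bibitem{ds} T.-C. Dinh, N. Sibony, {\it Sur les endomorphismes holomorphes permutables de $\P^k$}, Math. Ann. 324 (2002); arXiv:math/0007017.

\bibitem{er} A. Eremenko, {\it Some functional equations connected with the iteration of rational functions}, Leningrad Math. J. 1 (1990).

\bibitem{fa} P. Fatou, {\it Sur l'it\'eration analytique et les substitutions permutables}, J. Math. Pures Appl. (9) 2 (1923).

\bibitem{gr} M. Gromov, {\it Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{gu} V. Guedj, {\it Ergodic properties of rational mappings with large topological degree}, Ann. of Math. 161 (2005).

\bibitem{ha} R. Hain, {\it Higher Albanese manifolds}, in: Hodge theory, Lecture Notes in Math. 1246, Springer, 1987.

\bibitem{jsx} Z. Ji, J. Song, J. Xie, {\it Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem{ju} G. Julia, {\it M\'emoire sur la permutabilit\'e des fractions rationnelles}, Ann. Sci. \'Ecole Norm. Sup. 39 (1922).

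\bibitem{ka} L. Kaufmann, {\it Commuting pairs of endomorphisms of $\P^2$}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{myy} J. Moraga, J. I. Y\'a\~nez, W. Yeong, {\it Polarized endomorphisms of log Calabi--Yau pairs}, arXiv:2406.18092.

\bibitem{nz} H. Nie, S. Zhao, {\it Commuting skew products and twisted rational maps}, arXiv:2612.06103.

\bibitem{no} M. Nori, {\it Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{pa} F. Pakovich, {\it On mutually semiconjugate rational functions}, Arnold Math. J. 5 (2019).

\bibitem{ri} J. F. Ritt, {\it Permutable rational functions}, Trans. Amer. Math. Soc. 25 (1923).

\bibitem{wi} G. Willis, {\it Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices}, New York J. Math. 10 (2004).

\end{thebibliography}

\end{document}
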